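\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sloc}{\sigma_{\mathrm{loc}}}
\newcommand{\ddt}{\frac{d}{dt}\Big|_{t=0}}

\title{An adiabatic criterion for constant scalar curvature metrics}
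\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a projective manifold fibred over a curve, we study when its adiabatic classes contain constant scalar curvature K\"ahler metrics. We assume that one smooth fibre has such a metric and finitely many automorphisms. The other fibres and the relative polarization are arbitrary. Outside two borderline cases we settle the problem: the answer is governed by a local stability threshold of the fibration and by a Troyanov type inequality for its CM degree. An example shows that the local condition cannot be detected on the base. The proof uses the Darvas--Zhang quantization of the entropy to separate local degenerations from those that move the general fibre.
\end{abstract}

\tableofcontents

\section{The main results}

Let $f\colon X\to B$ be a surjective morphism with connected fibres, from a projective manifold of dimension $n=m+1\geq2$ onto a smooth curve of genus $g$. Let $L$ be an $f$-ample $\QQ$-line bundle, let $H$ be a fibre, and put $L_k:=L+kH$. The adiabatic problem asks whether $c_1(L_k)$ contains a constant scalar curvature K\"ahler (cscK) metric for all large $k$.

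For submersions there is a detailed theory, based on perturbing the cscK metrics of the fibres \cite{Fin04,Fin07,DS21a,Ort23}. With singular fibres, existence results have relied on a special form of $K_X$, as for minimal models \cite{JSS19} and Calabi--Yau fibrations over curves \cite{Hat22b}. In general, twisted K-semistability of the base is necessary \cite{DR19}. A stability notion for fibrations was proposed by Dervan--Sektnan \cite{DS21b} and developed for singular fibres by Hattori \cite{Hat22a}. One expects that stability of the fibration, together with suitable stability of the base, should also be sufficient. We prove a sharp statement of this kind under the following assumption:
\begin{equation}\label{eq:star}
\text{some smooth fibre $(X_b,L)$ has a cscK metric and finite automorphism group.}
\end{equation}
The other fibres may be unstable, reducible or non-reduced.

\paragraph{Invariants of the fibration.}
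Put $V_t:=(L+tK_X)^m\cdot H$ and $V:=V_0$. The average scalar curvature of the fibres is $\bar S:=-V_0'/V$, and the normalized CM degree of $f$ is
\[
\lambda:=\frac1V\Big(L^m\cdot K_{X/B}+\frac{\bar S}{n}L^n\Big).
\]
Fix $b\in B$. Let $\pi\colon Y\to X$ be a smooth model, isomorphic to $X$ away from $X_b$, such that $Y_b$ has simple normal crossing (snc) support. For an $\RR$-divisor $Z$ supported on $Y_b$ and $k\gg0$, set $\Lambda:=\pi^*L_k-Z$ and
\[
\lambda(Y,Z):=\frac1V\Big(\langle\Lambda^m\rangle\cdot(K_{Y/B}+Y_{b,\mathrm{red}}-Y_b)+\frac{\bar S}{n}\vol(\Lambda)\Big),
\]
where $\langle\cdot\rangle$ is the positive intersection product. This does not depend on $k\gg0$. We define
\[
\gamma_b:=1-\Big(\lambda-\inf_{Y,Z}\lambda(Y,Z)\Big)\leq1,\qquad \gamma:=\inf_{b\in B}\gamma_b .
\]
Thus $1-\gamma_b$ is the amount by which the CM degree can be lowered by changing the fibre over $b$.

A \emph{weighted set} $\ba=(v_i,a_i)_{i=0}^l$ consists of distinct divisorial valuations $v_i$ on $X$ and real numbers $a_i$, with $v_0$ the trivial valuation. It determines the largest non-Archimedean $L_k$-psh function $\phi=\phi_\ba$ such that $\phi(v_i)\leq a_i$ for all $i$. Every test configuration arises this way, and so does every model in the sense of Li. Writing $M,\Ent,J$ for the non-Archimedean K energy, entropy and $J$ functional, we put
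\[
\sigma_k:=\inf_{\ba}\frac{M(\phi_\ba)}{J(\phi_\ba)} .
\]
If $\sigma_k>0$, then $c_1(L_k)$ contains a cscK metric \cite{Li22}. If $\sigma_k<0$, then it contains none \cite{BJ25,DZ25}, and $(X,L_k)$ is K-unstable \cite{Tru26}.

We call $\ba$ \emph{vertical} if $a_0=0$ and each $v_i$ with $i\geq1$ is centred in a fibre. For such $\ba$, both $kM(\phi_\ba)$ and $k\Ent(\phi_\ba)$ converge as $k\to\infty$, and the limits are sums of local contributions of the fibres (Lemma \ref{lem:local}). The \emph{local threshold} of $(f,L)$ is
\[
\sloc:=\inf_{\ba\text{ vertical}}\ \lim_{k\to\infty}\frac{M(\phi_\ba)}{\Ent(\phi_\ba)} .
\]
Throughout, infima are taken over the sets with nonzero denominator. The condition $\sloc>0$ is a uniform form of fibration stability. It only involves degenerations that leave the general fibre untouched.

\paragraph{The adiabatic criterion.}
The definition of $\sloc$ fixes a degeneration and then lets $k\to\infty$. To produce metrics one has to fix $k$ and control all degenerations. Our main result exchanges the two operations.

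\begin{theorem}\label{thm:main}
Assume \eqref{eq:star}.\smallskip\\
(i) If $\sloc>0$, then $\lim_{k\to\infty}k\sigma_k=2\gamma+\lambda+2g-2$.\smallskip\\
(ii) If $\sloc<0$, then $\limsup_{k\to\infty}\sigma_k<0$.
\end{theorem}

\begin{corollary}\label{cor:main}
Assume \eqref{eq:star}.\smallskip\\
(i) If $\sloc>0$ and $2\gamma+\lambda+2g-2>0$, then $c_1(L_k)$ contains a cscK metric for all $k\gg0$. When $g\geq1$, the first inequality implies the second.\smallskip\\
(ii) If $\sloc<0$ or $2\gamma+\lambda+2g-2<0$, then $c_1(L_k)$ contains no cscK metric for any $k\gg0$.
\end{corollary}

Over $\PP^1$ the second condition says that the largest defect $1-\gamma_b$ is less than $\lambda/2$. This has the shape of Troyanov's condition for cone metrics \cite{Tro91}, with $\gamma_b$ in the role of a cone angle.

\paragraph{Quantization and the proof of Theorem \ref{thm:main}.}
Darvas--Zhang \cite{DZ25} replace the entropy by the energy gained under an Aubin--Yau deformation with parameter $t=1/\beta$. On the algebraic side, this deformation produces their log discrepancy models. It replaces $a_i$ by $a_i+tA(v_i)$, where $A$ is the log discrepancy (see also \cite{Xia23,DZ26}). We use it twice. On $X$, it turns a degeneration that barely moves the general fibre into a vertical one. On the general fibre, it preserves positivity in the direction of the base. The latter is the algebraic counterpart of the theorem of P\u{a}un \cite{Pau17} used in \cite{DZ25}.

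To state the resulting estimates we need some notation. Put $\bar k:=L_k^n/(nV)=k+O(1)$ and $c:=\lambda+2g-2$, and set
\[
\cN(\phi):=\bar k\,M(\phi)-c\,J(\phi),\qquad \cA(\phi):=\bar k\,\Ent(\phi).
\]
Normalize $\phi=\phi_\ba$ so that $\sup\phi=a_0=0$. For $\tau<0$, the \emph{truncation} $\phi^\tau$ is obtained by lowering $a_0$ to $\tau$. Choose a smooth model $\pi\colon Y\to X$ on which $v_i=c_i\ord_{E_i}$ for $i\geq1$, and define the \emph{level class}
\begin{equation}\label{eq:level}
\Lambda_\tau:=\pi^*L_k-\sum_E\ \max_{i:\,E_i=E}\frac{(\tau-a_i)^+}{c_i}\,E .
\end{equation}
For $s\geq0$ let $z(s,\tau):=V^{-1}\langle(\Lambda_\tau-sH)^m\rangle\cdot H\in[0,1]$, with $z(s,\tau)=0$ if $\Lambda_\tau-sH$ is not big. Finally, put
\[
w(\tau):=\frac{\vol(\Lambda_\tau)}{nV}=\int_0^\infty z(s,\tau)\,ds,\qquad
S(\tau):=\int_0^\infty\min(z,1-z)(s,\tau)\,ds .
\]
The quantity $S(\tau)$ measures how far $\Lambda_\tau$ is from being of the form $L_{k'}$. The following three estimates are Corollary \ref{cor:barrier}, Proposition \ref{prop:inner} and Proposition \ref{prop:outer}. Their constants do not depend on $k$, $\ba$ or $\tau_0<0$.

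\smallskip
\noindent(A) There are $C_1,C>0$ such that $\int_{-\infty}^{\tau_0}(S-C_1)^+d\tau\leq C\cA(\phi^{\tau_0})$.

\smallskip
\noindent(B) Assume $\sloc>0$. For every $\eta\in(0,1)$ there are $\theta,c_1,k_0>0$ such that, if $k\geq k_0$ and $z(0,\tau_0)>1-\theta$, then
\[
\cN(\phi^{\tau_0})\geq2(1-\eta)\gamma\,J(\phi^{\tau_0})+c_1\cA(\phi^{\tau_0}).
\]
\noindent(C) Assume \eqref{eq:star}. There is $\delta>0$ with the following property. For every $\varepsilon>0$ there are $\theta,C_\varepsilon>0$ such that, if $z(0,\tau_0)>1-\theta$, then
\[
\cN(\phi)-\cN(\phi^{\tau_0})\geq\delta\int_{\tau_0}^0S\,d\tau-\varepsilon\cA(\phi^{\tau_0})-C_\varepsilon|\tau_0|\big(S(\tau_0)+1\big).
\]
Given these, it only remains to truncate at a well chosen level.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (ii) and the bound $\limsup k\sigma_k\leq2\gamma+c$ are contained in Proposition \ref{prop:upper}. Assume $\sloc>0$. The same proposition gives $\gamma>0$.

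Fix $\eta\in(0,1)$. Apply (B), then (C) with $\varepsilon=c_1/2$, and let $\theta$ be the smaller of the two constants. Let $\phi$ be as above, with $J:=J(\phi)>0$, and put
\[
Q:=J+\int_{-\infty}^0(S-C_1)^+d\tau .
\]
By \eqref{eq:energy} below, $J(\phi^{\tau_0})\geq J-|\tau_0|$. Adding (B) and (C) and using (A), we find $c_2,C_2>0$ such that, whenever $k\geq k_0$ and $z(0,\tau_0)>1-\theta$,
\begin{equation}\label{eq:sum}
\cN(\phi)\geq2(1-\eta)\gamma J+c_2(Q-J)-C_2|\tau_0|\big((S(\tau_0)-C_1)^++1\big).
\end{equation}
Choose $\varepsilon_1,\varepsilon_2\in(0,1)$ with $C_2\big(\varepsilon_1+1/\log\varepsilon_2^{-1}\big)\leq\min(c_2,\eta)$. There is a level $\tau_0\in[-\varepsilon_1Q,-\varepsilon_1\varepsilon_2Q]$ such that
\[
|\tau_0|\,(S(\tau_0)-C_1)^+\leq Q/\log\varepsilon_2^{-1}.
\]
Indeed, otherwise integration against $d\tau/|\tau|$ would give $\int(S-C_1)^+d\tau>Q$. In particular $S(\tau_0)\leq C_3$, with $C_3$ independent of $k$ and $\phi$.

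We check that $z(0,\tau_0)>1-\theta$ once $k$ is large. If not, then $z(s,\tau_0)\leq1-\theta$ for all $s$, so $w(\tau_0)\leq S(\tau_0)/\theta\leq C_3/\theta$. On the other hand, $J=\int_{-\infty}^0(1-w/\bar k)\,d\tau$ and $w$ is non-increasing, so $w(-2J)\geq\bar k/2$. Since $w^{1/n}$ is concave on $(-\infty,0)$ and $|\tau_0|\geq\varepsilon_1\varepsilon_2J$, we get $w(\tau_0)\geq(\varepsilon_1\varepsilon_2/2)^n\bar k/2$. The two bounds contradict each other for $k$ beyond a value independent of $\phi$.

So \eqref{eq:sum} applies, and its last term is at most $\min(c_2,\eta)Q\leq c_2(Q-J)+\eta J$. Hence $\cN(\phi)\geq(2\gamma-3\eta)J$. This means that $\bar k\sigma_k\geq2\gamma+c-3\eta$ for all large $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Everything except the claim for $g\geq1$ follows from Theorem \ref{thm:main} and Proposition \ref{prop:upper}. If $\sloc>0$, that proposition gives $\gamma>0$. The fibre in \eqref{eq:star} is asymptotically Chow stable \cite{Don01}, so $\lambda\geq0$ by \cite{FR06}.
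\end{proof}

\paragraph{The local condition.}
For Calabi--Yau fibrations over curves, Hattori's criterion \cite{Hat22b} only involves the base. Our last result shows that this is a special feature of that case, and that $\sloc>0$ is compatible with arbitrarily bad fibres.

\begin{theorem}\label{thm:examples}
(i) Over any curve $B$ there are fibred surfaces $(X,L)$ satisfying \eqref{eq:star}, with $\lambda$ and $1-\gamma$ arbitrarily small, such that $\sloc<0$.\smallskip\\
(ii) If $K_X$ is $f$-ample, then \eqref{eq:star} holds and $\sloc>0$ for every $L$ in a neighbourhood of $K_X$ in $N^1(X)$.
\end{theorem}

Other ingredients of the proof have earlier sources. Applying the stability of the general fibre to filtrations coming from the base goes back, for Fano fibrations, to Codogni--Patakfalvi and Xu--Zhuang \cite{CP21,XZ20}. Our slices are also close in spirit to the refinements of Abban--Zhuang \cite{AZ22}. Lemma \ref{lem:vertical} is a relative form of the multiplier ideal approximation of \cite{BBJ21}, and Theorem \ref{thm:examples}(i) uses the mechanism discovered by Odaka \cite{Oda13}.

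We do not decide the borderline cases $\sloc=0$ and $2\gamma+c=0$. Bases of higher dimension, and general fibres with continuous automorphism groups, are not treated here.

\section{Preliminaries}

Scaling $L$ and adding a multiple of $H$ does not affect our statements, so we assume that $L$ is a very ample line bundle on $X$. We take $k\geq1$ rational. Constants denoted by $C$ depend only on $(f,L)$.

\paragraph{Non-Archimedean potentials.}
We recall what we need from \cite{BJ22,BJI,BJII}. Let $W$ be a projective manifold of dimension $d$, with an ample $\QQ$-line bundle $\omega$. A \emph{potential} is a continuous $\omega$-psh function on $W^{\mathrm{an}}$. Potentials are uniform limits of Fubini--Study functions $v\mapsto\max_j(\lambda_j-v(D_j))$, where the $D_j\sim_\QQ\omega$ are effective with empty intersection. They attain their supremum at $v_0$.

We use the energy pairing $(\zeta_0,\phi_0)\cdots(\zeta_d,\phi_d)$, the Monge--Amp\`ere energy $E$, the probability measure $\MA(\phi)$, and the functionals $I$ and $J=\sup-E$. We have $\Ent(\phi)=\int A\,\MA(\phi)$ and $M=\Ent+R$, where $R$ is the derivative of $E$ with respect to the class in the direction $K_W$.

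\smallskip
\noindent(F1) The measure $\MA(\phi_\ba)$ is carried by those $v_i$ with $\phi_\ba(v_i)=a_i$. The energy $E(\phi_\ba)$ is a concave $C^1$ function of the weights, and its partial derivatives are the masses of $\MA(\phi_\ba)$. Every probability measure on finitely many divisorial valuations is of this form.

\smallskip
\noindent(F2) An effective $D\sim_\QQ\omega$ has \emph{level} $\tau$ for $\phi$ if $\tau-v(D)\leq\phi(v)$ for all $v$. Let $y(\tau)$ be the volume of the series of such divisors, divided by $\omega^d$. Then
\begin{equation}\label{eq:energy}
J(\phi)=\int_{-\infty}^{\sup\phi}(1-y(\tau))\,d\tau .
\end{equation}
For $\phi=\phi_\ba$, having level $\tau$ means that $v_i(D)\geq\tau-a_i$ for all $i$. If $\tau<\sup\phi$, the class $\Lambda_\tau$ defined as in \eqref{eq:level} is big, and $y(\tau)=\vol(\Lambda_\tau)/\omega^d$.

\smallskip
\noindent(F3) If $\sup\phi_\ba=0$ and $\zeta\in N^1(W)$, then
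\[
\ddt\int_{-\infty}^0\big(\vol(\Lambda_\tau+t\pi^*\zeta)-(\omega+t\zeta)^d\big)d\tau=(\zeta,0)\cdot(\omega,\phi_\ba)^d .
\]

\noindent(F4) The functional $I$ satisfies a quasi-triangle inequality, and $I(\phi,0)\leq(d+1)J(\phi)$. If $C\omega\pm K_W$ are nef, then
\[
|R(\phi)-R(\psi)|\leq C'\,I(\phi,\psi)^\alpha\max(J(\phi),J(\psi))^{1-\alpha},
\]
where $\alpha\in(0,1)$ and $C'$ depend only on $d$ and $C$.

\smallskip
We write $\ba+tA$ for the set $(v_i,a_i+tA(v_i))$. Note that $A(v_0)=0$. Let $\phi_t$ be the potential of $\ba+tA$ in the class $\omega+tK_W$. By (F1) and (F3),
\begin{equation}\label{eq:DZ}
M(\phi_\ba)=\ddt E(\phi_t).
\end{equation}
This is the form in which we use the limit $K^\beta\to K$ of \cite[Theorem 1.2]{DZ25}.

Suppose that $\phi$ is a Fubini--Study function determined on an snc test configuration with vertices $v_i$, and that $a_i=\phi(v_i)$. Then $\phi=\phi_\ba$ and
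\begin{equation}\label{eq:logdisc}
\phi_t\leq\phi+tA
\end{equation}
(cf.\ \cite[\S9]{DZ25}). Indeed, retraction to the dual complex increases $\phi_t$, preserves $\phi$ and decreases $A$. On each face, $\phi_t$ is convex while $\phi$ and $A$ are affine.

\paragraph{Volumes and slices.}
The volume is $C^1$ on the big cone, with differential $n\langle\Lambda^{m}\rangle$ on $X$ and its models \cite{BFJ09}. This gives the formula for $w(\tau)$ in \S1. For a very general fibre $F$, the number $Vz(s,\tau)$ is the restricted volume of $\Lambda_\tau-sH$ along $F$, whenever this class is big \cite{BFJ09,LM09}. The function $z$ is non-increasing in both variables, and $z^{1/m}$ is concave where it is positive.

Let $\Lambda_{\tau,t}$ be the level class of $\ba+tA$ in the class $L_k+tK_X$, and put
\[
\Phi(\tau):=\ddt\frac{\vol(\Lambda_{\tau,t})}{nV_t}.
\]
For $\tau\notin\{a_i\}$, away from finitely many further values, $\Lambda_{\tau,t}$ moves in the direction $\pi^*K_X+\sum A(E)E$. The sum is over the divisors $E$ with positive coefficient in \eqref{eq:level}. For very negative $\tau$ we have $\Phi(\tau)=c$. So \eqref{eq:energy} and \eqref{eq:DZ} give
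\begin{equation}\label{eq:Nlevel}
\cN(\phi)=\int_{-\infty}^{\sup\phi}(\Phi(\tau)-c)\,d\tau .
\end{equation}
For $\sup\phi=0$ and $\zeta\in N^1(X)$, put $\bar S_\zeta:=-m\,\zeta\cdot L^{m-1}\cdot H/V$ and
\[
\cE_\zeta(\phi):=\frac1{nV}\Big((\zeta,0)\cdot(L_k,\phi)^n+\frac{\bar S_\zeta}{n+1}(L_k,\phi)^{n+1}\Big).
\]
We extend $\cE_\zeta$ by translation invariance. By (F3), $\cN=\cA+\cE_{K_X}$.

\paragraph{The general fibre.}
Assume \eqref{eq:star}. The Mabuchi functional of that fibre is coercive \cite{BDL20}, and hence so are those of the nearby fibres \cite[Theorem A]{PTT}. Coercivity implies $M\geq\delta J$ for some $\delta>0$ \cite{BJ25,DZ25}, and the best such $\delta$ stays positive under small changes of the polarization \cite{BJII}. So there are $\delta_0,t_0>0$ and \emph{uncountably many} smooth fibres $F$ such that
\begin{equation}\label{eq:fibre}
M\geq\delta_0J\quad\text{for all weighted sets on }(F,L+tK_F),\ 0\leq t\leq t_0 .
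\end{equation}
In \S\ref{sec:positivity}, a very general fibre will be chosen among these.

\section{Comparison with potentials on the base}

We show that a potential on $X$ is close to one pulled back from $B$. The error is controlled by the entropy, uniformly in $k$. Put $C_0:=L^n/V$.

\begin{lemma}\label{lem:izumi}
Let $k'\geq0$, and let $D\equiv L_{k'}$ be an effective $\QQ$-divisor. Let $G$ be the largest $\QQ$-divisor on $B$ with $f^*G\leq D$. Then $\deg G\leq k'+C_0$, and $v(D-f^*G)\leq CA(v)$ for every divisorial valuation $v$. After shrinking $G$ and enlarging $C$, we may also arrange that $0\leq\deg G\leq k'$.
\end{lemma}

\begin{proof}
Put $D':=D-f^*G$. The degree bound follows from $D'\cdot L^m\geq0$. For the second claim it suffices to bound the multiplicity of $D'$ at each point $x\in X_b$. Near $X_b$, write $D'=D''+\sum_je_jE_j$, where $D''$ is horizontal and the $E_j$ are the components of $X_b$. By maximality of $G$, some $e_j$ vanishes. Intersecting with $E_j\cdot L^{m-1}$ gives
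\[
\sum_{i\neq j}e_i\,E_i\cdot E_j\cdot L^{m-1}\leq E_j\cdot L^m-e_j\,E_j^2\cdot L^{m-1}.
\]
Since $X_b$ is connected and only finitely many fibres are reducible, all the $e_j$ are bounded. If $x\in E_j$, we cut $E_j$ by $m-1$ general members of $|L|$ through $x$ and obtain $\operatorname{mult}_xD''\leq D''\cdot E_j\cdot L^{m-1}\leq V$.

For the last claim, remove from $G$ an effective divisor of degree at most $C_0$, and use the bound $v(X_b)\leq CA(v)$, which is uniform in $b$.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $\phi$ be a potential for $L_k$ with $\sup\phi=0$. There is a potential $u$ on $B$, for a class of degree $k$, such that $\sup u=0$ and $\phi\leq u\leq\phi+CA$ on $X^{\mathrm{an}}$.
\end{lemma}

\begin{proof}
Let $m_E$ be the multiplicity of a component $E$ of $X_b$. For $r\geq0$ set
\[
u_0(r\ord_b):=\max_{E\subset X_b}\phi\big(rm_E^{-1}\ord_E\big).
\]
If $\phi=\max_j(\lambda_j-v(D_j))$, then $u_0=\max_j(\lambda_j-v(f^*G_j))$, where $G_j$ is the maximal divisor that Lemma \ref{lem:izumi} attaches to $D_j$. So $u_0$ is a potential for a class of degree $k+C_0$, and $\phi\leq u_0\leq\phi+CA$. These properties pass to uniform limits.

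Take $u:=\frac{k}{k+C_0}u_0$. Since $|u_0(r\ord_b)|\leq(k+C_0)r$, we have $0\leq(u-u_0)(v)\leq C_0\,v(X_b)\leq CA(v)$ for $v$ centred in $X_b$.
\end{proof}

For $\tau<0$, let $G_\tau$ be the divisor on $B$ whose coefficient at $b$ is $\sup_{r>0}(\tau-u(r\ord_b))/r$. It is effective, of degree at most $k$, and convex in $\tau$. It vanishes for $\tau\leq\min u$. The divisors of level $\tau$ for $u$ are those containing $f^*G_\tau$. In particular, every divisor of level $\tau$ for $\phi$ contains $f^*G_\tau$. By \eqref{eq:energy} and concavity of $E$,
\begin{equation}\label{eq:gap}
\int_{-\infty}^0\big(\bar k-\deg G_\tau-w(\tau)\big)d\tau=\bar k\big(E(u)-E(\phi)\big)\leq\bar k\int(u-\phi)\MA(\phi)\leq C\cA(\phi),
\end{equation}
and the integrand on the left is non-negative.

\begin{corollary}\label{cor:barrier}
For $\phi=\phi_\ba$ with $\sup\phi=0$ we have
\[
J(\phi)\leq\tfrac12|\min u|+\frac Ck\cA(\phi),\qquad\int_{-\infty}^0(S-2C_0)^+d\tau\leq C\cA(\phi).
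\]
In particular, (A) holds with $C_1=2C_0$.
\end{corollary}

\begin{proof}
By convexity, $\int\deg G_\tau\,d\tau\leq\frac k2|\min u|$. With \eqref{eq:gap} this gives the first inequality. Next, $z(s,\tau)=0$ for $s>k-\deg G_\tau+C_0$, by the degree bound of Lemma \ref{lem:izumi}. Therefore
\[
S(\tau)\leq C_0+\int_0^{k-\deg G_\tau}(1-z)\,ds\leq2C_0+\bar k-\deg G_\tau-w(\tau),
\]
and \eqref{eq:gap} gives the second inequality. For (A), apply it to $\phi^{\tau_0}-\tau_0$.
\end{proof}

The barrier $u$ also yields a continuity estimate for the energy part of $\cN$ that does not deteriorate with $k$.

\begin{lemma}\label{lem:continuity}
Let $\phi\leq\psi$ be potentials for $L_k$ with the same supremum, and put $p:=\bar k\int(\psi-\phi)\MA(\phi)$. If $\varepsilon L\pm\zeta$ are nef, then
\[
|\cE_\zeta(\psi)-\cE_\zeta(\phi)|\leq C\varepsilon\big(p+\sqrt{p\,\cA(\phi)}\big).
\]
\end{lemma}

\begin{proof}
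Assume $\sup\phi=0$. Write $h:=\psi-\phi\geq0$ and $\omega_\phi:=L_k+dd^c\phi$, so that $\int h\,\omega_\phi^n=nVp$. The change in $(L_k,\cdot)^{n+1}$ lies in $[0,Cp]$, by monotonicity and concavity. The change in $(\zeta,0)\cdot(L_k,\cdot)^n$ has absolute value at most
\[
\varepsilon\sum_{i=0}^{n-1}\int h\,L\wedge\omega_\phi^i\wedge\omega_\psi^{n-1-i}\leq n\varepsilon\int h\,L\wedge\omega_\phi^{n-1}\leq n\varepsilon\int h\,\omega_u\wedge\omega_\phi^{n-1}.
\]
Here we used the Hodge index theorem, and then the fact that $\omega_u-L$ is semipositive.

Again by the Hodge index theorem, $\|e\|^2:=-\int e\,dd^ce\wedge\omega_\phi^{n-1}$ defines a seminorm. Since $h$ and $u-\phi$ are non-negative,
\[
\|h\|^2\leq\int h\,\omega_\phi^n,\qquad\|u-\phi\|^2\leq\int(u-\phi)\,\omega_\phi^n\leq C\cA(\phi).
\]
The Cauchy--Schwarz inequality gives $\int h\,\omega_u\wedge\omega_\phi^{n-1}\leq\int h\,\omega_\phi^n+\|h\|\,\|u-\phi\|$, which proves the lemma.
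\end{proof}

\section{The threshold of vertical models}

We say that a vertical weighted set is \emph{free} for $k$ if $z(0,\tau)=1$ for all $\tau<0$. Every vertical set is free for $k\gg0$. For a vertical set we take the model $Y$ to be isomorphic to $X$ away from finitely many fibres, and snc along these.

\begin{lemma}\label{lem:local}
Let $Z,Z'$ be vertical $\RR$-divisors on $Y$, and let $\zeta\in N^1(X)$. Suppose that $\Lambda:=\pi^*L_k-Z$ is big and that $\langle\Lambda^m\rangle\cdot H=V$. Then
\[
\ddt\frac{\vol\big(\Lambda+t(\pi^*\zeta+Z')\big)-(L_k+t\zeta)^n}{n\,(L+t\zeta)^m\cdot H}
\]
does not change when $k$ is increased. It is a sum of terms indexed by $b\in B$, each depending only on the parts of $Z$ and $Z'$ over $b$.
\end{lemma}

\begin{proof}
Put $\Lambda^t:=\Lambda+t(\pi^*\zeta+Z')$. A restricted volume along a fibre is at most the volume on that fibre. Hence, for $s\geq0$ and small $|t|$,
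\[
\vol(\Lambda^t+sH)-\vol(\Lambda^t)\leq ns\,(L+t\zeta)^m\cdot H,
\]
with equality at $t=0$. So both sides have the same derivative at $t=0$, which is the first claim.

Now take $k\gg0$, and rational data by continuity. The direct images on $B$ of $q\Lambda^t$ and $q(L_k+t\zeta)$ agree away from finitely many points, and they have no $H^1$ when $q$ is large and divisible. The difference of their spaces of sections is therefore the sum of their local indices at these points. This gives the second claim.
\end{proof}

Suppose that $\ba$ is free, and let $\ba_b$ be its part over $b$. By Lemma \ref{lem:local}, $\Phi-c=\sum_b\Psi_b$, where $\Psi_b$ depends only on $\ba_b$. The numbers $\cN(\phi_\ba)$ and $\cA(\phi_\ba)$ are additive over $b$, and they do not change when $k$ is increased. The same holds for $\bar kJ(\phi_\ba)$, so $J(\phi_\ba)\to0$. It follows that $\sloc$ is the infimum of $\cN/\cA$ over free sets.

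Suppose that every component $E_j$ of $Y_b$ appears in \eqref{eq:level} with positive coefficient, and let $Z$ be the part over $b$ of the divisor subtracted there. Since $\pi^*K_X+\sum_jA(E_j)E_j=K_Y+Y_{b,\mathrm{red}}$ near $Y_b$, we get
\begin{equation}\label{eq:psi}
\Psi_b(\tau)=1+\lambda(Y,Z)-\lambda\geq\gamma_b .
\end{equation}

\begin{proposition}\label{prop:upper}
We always have $\limsup k\sigma_k\leq2\gamma+c$. If $\sloc<0$, then $\limsup\sigma_k<0$. If $\sloc>0$, then $\gamma>0$.
\end{proposition}

\begin{proof}
Fix $b$ and $(Y,Z)$, and put $\Psi:=1+\lambda(Y,Z)-\lambda$. Adding a multiple of $Y_b=\sum m_jE_j$ to $Z$, we may assume that $Z=\sum e_jm_jE_j$ with $e_j>0$. For $T>0$ consider the vertical set with $v_j=m_j^{-1}\ord_{E_j}$ and $a_j=-T-e_j$. It is free as soon as $T\leq k-C_Z$, for a constant $C_Z$ depending on $Z$.

For $\tau\in(-T,0)$ the level class is $\pi^*L_k-Z-(\tau+T)Y_b$. The lower levels contribute a bounded amount. Thus, as $T\to\infty$,
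\[
\cN=\Psi T+O(1),\qquad\cA\geq\lct(X,X_b)\,T-O(1),\qquad\bar kJ=\tfrac12T^2+O(T).
\]
For the entropy we used $\sum A(E_j)E_j\geq\lct(X,X_b)\,Y_b$. Taking $T=k-C_Z$ gives $\limsup k\sigma_k\leq2\Psi+c$, and hence the first claim. If $\sloc>0$, we also get $\Psi\geq\sloc\min_b\lct(X,X_b)$. This minimum is positive, so $\gamma>0$.

If $\sloc<0$, fix a vertical set with $\cN<0$. Then $M/J=(\cN+cJ)/(\bar kJ)$ converges to a negative number as $k\to\infty$.
\end{proof}

\begin{proposition}\label{prop:vertical}
Assume $\sloc>0$, and let $\eta\in(0,1)$. There is $k_0$ such that every free set with $k\geq k_0$ satisfies
\[
\cN(\phi)\geq2(1-\eta)\gamma\,J(\phi)+\tfrac12\eta\,\sloc\,\cA(\phi).
\]
\end{proposition}

\begin{proof}
Let $u$ be as in Lemma \ref{lem:barrier}, and put $d:=|\min u|$. We claim that $\cN(\phi)\geq\gamma d$. This is clear if $d=0$. Otherwise, choose $b$ such that the minimum of $u$ is attained over $b$, and let $\tau\in(-d,0)$.

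The divisor $G_\tau$ contains $b$, so the divisors of level $\tau$ vanish along every component of $Y_b$ to an order bounded away from zero. If a component $E_j$ has coefficient zero in \eqref{eq:level}, this means that $\vol(\Lambda_\tau-\varepsilon E_j)=\vol(\Lambda_\tau)$ for small $\varepsilon>0$. Hence $\langle\Lambda_\tau^m\rangle\cdot E_j=0$. Such components may therefore be added to the direction of differentiation, and \eqref{eq:psi} holds for almost every $\tau\in(-d,0)$.

Since $\sloc>0$, the sets $\ba_{b'}$ with $b'\neq b$ contribute non-negatively to $\cN$. So does the truncation of $\ba_b$ at $-d$, which is vertical after a translation. By \eqref{eq:Nlevel}, $\cN(\phi)\geq\int_{-d}^0\Psi_b\,d\tau\geq\gamma d$, as claimed.

By Corollary \ref{cor:barrier} and $0<\gamma\leq1$, we obtain $\cN\geq2\gamma J-\frac Ck\cA$. We also have $\cN\geq\sloc\cA$. Combine the two inequalities with weights $1-\eta$ and $\eta$.
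\end{proof}

\section{Quantization makes models vertical}

For $t>0$, let $\tilde z$ be the slice function of $\ba+tA$, taken in the \emph{same} class $L_k$. Clearly $\tilde z\geq z$. The next lemma says that quantization fills up every slice that was nearly full.

\begin{lemma}\label{lem:vertical}
For every $t>0$ there is $\theta(t)\in(0,1/2)$, independent of $k$ and $\ba$, with the following property. If $0\leq s<k$ and $z(s,\tau)>1-\theta(t)$, then $\tilde z(s,\tau)=1$. Moreover, $a_i+tA(v_i)\geq\tau$ for every $v_i$ whose centre dominates $B$.
\end{lemma}

\begin{proof}
Increasing $s$ slightly, we may assume that it is rational. Let $r\geq2$ be an integer to be chosen later, and put $\theta:=r^{-m}/V$, shrinking it if needed so that $\theta<1/2$.

\emph{Step 1. A divisor with mild singularities on a fibre.} Let $F$ be a very general fibre. Consider the sections of $qL_{k-s}$ with $v_i\geq q(\tau-a_i)$ for all $i$. By Fujita approximation for restricted volumes, for $q>r$ sufficiently divisible their restrictions to $F$ have a moving part $P$ with $(P/q)^m>V-r^{-m}$.

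Their base ideal on $F$ then has multiplicity less than $q/r$ at every point. Indeed, otherwise $P/q$ would be dominated by the nef class $L-r^{-1}E_x$ on the blow-up of $F$ at a point, and this class has volume $V-r^{-m}$. So a general member, divided by $q$, is a divisor $D\sim_\QQ L_{k-s}$ with $v_i(D)\geq\tau-a_i$ and $\cJ(F,rD|_F)=\cO_F$.

\emph{Step 2. Global generation.} By Lemma \ref{lem:izumi}, we can write $D=f^*G+D'$ with $D'\equiv L_{k'}$, $k'\geq0$ and $v(D')\leq CA(v)$. By the restriction theorem, $\cJ(rD')$ is trivial near $F$. Its cosupport is therefore vertical.

Fix an integer $r_0>0$ such that $r_0L-K_X-(n+1)L-H$ is globally generated. The class $(r+1)L+\lceil rk'\rceil H-rD'$ is ample. By Nadel vanishing and Castelnuovo--Mumford regularity \cite[Proposition 9.4.26]{Laz04}, the sheaf
\[
\cJ(rD')\otimes\cO_X\big((r+r_0)L+(\lceil rk'\rceil-1)H\big)
\]
is globally generated. Divide this linear system by $r+r_0$, and add $f^*G$ and a non-negative multiple of $H$. We obtain a $\QQ$-linear system $\mathfrak d\equiv L_{k-s}$ whose base locus is vertical. Since $v(\cJ(rD'))\geq rv(D')-A(v)$,
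\[
v(\mathfrak d)\geq v(D)-\frac{r_0\,v(D')+A(v)}{r+r_0}\geq v(D)-\frac{Cr_0+1}{r}A(v).
\]
Choose $r\geq(Cr_0+1)/t$. Then $v_i(\mathfrak d)\geq\tau-a_i-tA(v_i)$ for all $i$. As $\mathfrak d$ is free on the general fibre, $\tilde z(s,\tau)=1$. If the centre of $v_i$ dominates $B$, then $v_i(\mathfrak d)=0$, which gives the last claim.
\end{proof}

Fix $\tau_0<0$. Let $\tilde\phi$ be the potential of $\ba+tA$ in the class $L_k$, truncated at $\tau_0$. Then $\tilde\phi\geq\phi^{\tau_0}$, and both potentials have supremum $\tau_0$. Along this deformation, $\bar kE$ is a concave function of $t$ with derivative $\cA$, by (F1). Also, $\tilde\phi\leq\phi^{\tau_0}+tA$ on the support of $\MA(\phi^{\tau_0})$. Hence
\begin{equation}\label{eq:quant}
\cA(\tilde\phi)\leq\cA(\phi^{\tau_0}),\qquad
\bar k\big(E(\tilde\phi)-E(\phi^{\tau_0})\big)\leq\bar k\int(\tilde\phi-\phi^{\tau_0})\MA(\phi^{\tau_0})\leq t\,\cA(\phi^{\tau_0}).
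\end{equation}

\begin{proposition}\label{prop:inner}
Estimate (B) holds.
\end{proposition}

\begin{proof}
Let $t\in(0,1)$, and suppose that $z(0,\tau_0)>1-\theta(t)$. By Lemma \ref{lem:vertical}, the constraints that the horizontal valuations impose on $\tilde\phi$ are redundant, and $\tilde z(0,\tau)=1$ for $\tau\leq\tau_0$. So $\tilde\phi-\tau_0$ comes from a free vertical set.

Write $\cA:=\cA(\phi^{\tau_0})$. By Lemma \ref{lem:continuity} and \eqref{eq:quant},
\[
\cN(\phi^{\tau_0})\geq\cN(\tilde\phi)+\big(\cA-\cA(\tilde\phi)\big)-C\sqrt t\,\cA,\qquad J(\tilde\phi)\geq J(\phi^{\tau_0})-t\cA .
\]
Put $c_1:=\frac12\min(1,\eta\sloc/2)$. For $k\geq k_0$, Proposition \ref{prop:vertical} and $\cA(\tilde\phi)\leq\cA$ give
\[
\cN(\phi^{\tau_0})\geq2(1-\eta)\gamma\,J(\phi^{\tau_0})+\big(2c_1-C\sqrt t-2t\big)\cA .
\]
It remains to choose $t$ small and to take $\theta=\theta(t)$.
\end{proof}

\section{Positivity along the general fibre}\label{sec:positivity}

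We now assume \eqref{eq:star} and estimate the contribution of the levels above $\tau_0$. There are three steps.

\paragraph{Step 1. A truncated stability inequality on the fibre.}
Let $F$ satisfy \eqref{eq:fibre}. For a function $y\colon(-\infty,0)\to[0,1]$ put
\[
\Theta(y):=\delta\int_{\tau_0}^0\min(y,1-y)\,d\tau-C|\tau_0|\big(1-y(\tau_0)\big)-C\int_{-\infty}^{\tau_0}(1-y)\,d\tau .
\]
The constants $\delta,C>0$ are fixed in the next proof, and do not depend on $F$.

\begin{lemma}\label{lem:fibre}
Let $\varphi$ be a Fubini--Study function on $(F,L)$ with $-T\leq\varphi\leq0$, and let $\tau_0\in[-T,0)$. Let $\varphi_t$ be its deformation in the class $L+tK_F$, as in \eqref{eq:logdisc}. Denote by $y$ and $y_t$ the normalized level volumes of $\varphi$ and $\varphi_t$. Then, for $0<t\leq t_0$,
\[
\int_{\tau_0}^0(y_t-y)\,d\tau\geq t\,\Theta(y)-Ct^2T .
\]
\end{lemma}

\begin{proof}
Write $\psi:=\varphi_t$, and let $\psi^{\tau_0}$ be its truncation. We first show that
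\begin{equation}\label{eq:trunc}
M(\psi)-M(\psi^{\tau_0})\geq\Theta(y_t).
\end{equation}
If $\tau_0\geq\sup\psi$, the left side is zero and the right side is non-positive. So assume $\tau_0<\sup\psi$. Put $\rho:=1-y_t(\tau_0)$ and $\mu:=\MA(\psi)$.

By (F1) and \eqref{eq:energy}, the mass of $\mu$ at a non-trivial valuation is the integral over $\tau$ of a non-negative density. Truncation discards the levels above $\tau_0$. Hence $\MA(\psi^{\tau_0})=\mu^-+(1-\rho)\delta_{v_0}$, where $\mu^-\leq\mu$ has mass $\rho$. We have $\psi=\psi^{\tau_0}$ on the support of $\mu^-$.

Let $\psi'$ solve $\MA(\psi')=\mu-\mu^-+\rho\,\delta_{v_0}$ with $\sup\psi'=\sup\psi$. Then $\Ent(\psi')=\Ent(\psi)-\Ent(\psi^{\tau_0})$, and
\[
I(\psi,\psi')=\int(\psi'-\psi)\,d\mu^-\leq\rho|\tau_0|+\int(\tau_0-\psi^{\tau_0})\,d\mu^-\leq\rho|\tau_0|+(m+1)J(\psi^{\tau_0}).
\]
By \eqref{eq:fibre}, (F4) and Young's inequality,
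\begin{align*}
M(\psi)-M(\psi^{\tau_0})&=M(\psi')+\big(R(\psi)-R(\psi')\big)-R(\psi^{\tau_0})\\
&\geq\tfrac12\delta_0J(\psi')-CI(\psi,\psi')-CJ(\psi^{\tau_0})\\
&\geq\delta J(\psi)-C\rho|\tau_0|-CJ(\psi^{\tau_0}).
\end{align*}
In view of \eqref{eq:energy}, this proves \eqref{eq:trunc}.

Now put $U(t):=\int_{\tau_0}^0(y_t-y)\,d\tau$. Up to a constant, $U(t)=E(\varphi_t)-E(\varphi_t^{\tau_0})$. So \eqref{eq:DZ} and \eqref{eq:trunc} give $U'(t)\geq\Theta(y_t)$.

For a nef class $P\leq L$ on a model of $F$, Siu's inequality gives
\begin{equation}\label{eq:siu}
\vol(P+tK_F)\geq\vol(P-CtL)\geq P^m-mCtV .
\end{equation}
Applied to Fujita approximations of the level classes, it shows that $y_t\geq y-Ct$. In particular $|y_t-y|\leq y_t-y+2Ct$. Moreover $y_t=y=1$ below the level $-T$. It follows that
\[
U'(t)\geq\Theta(y)-\delta U(t)-CtT .
\]
Since $U(0)=0$ and $|\Theta(y)|\leq CT$, integration gives the result.
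\end{proof}

\paragraph{Step 2. Extension from the fibre.}
Let $z_t(s,\tau)$ be the slice function of $\ba+tA$ in the class $L_k+tK_{X/B}$, normalized by $V_t$. Adding $t(2g-2)H$ changes the normalized volume by at most $|2g-2|t$. Therefore
\begin{equation}\label{eq:slices}
\int_{\tau_0}^0\Phi\,d\tau\geq\liminf_{t\to0^+}\frac1t\int_0^\infty\!\!\int_{\tau_0}^0(z_t-z)\,d\tau\,ds-|2g-2|\,|\tau_0| .
\end{equation}

Let $s,\tau,t$ be rational, with $t>0$ and $\Lambda_\tau-sH$ big. For divisible $q$, let $\fb_q\subset\cO_X$ be the base ideal of the sections of $qL_{k-s}$ with $v_i\geq q(\tau-a_i)$ for all $i$. There are only countably many such data, so we can fix a fibre $F$ that satisfies \eqref{eq:fibre} and is very general for all of them.

\begin{lemma}\label{lem:extension}
Consider the series of effective divisors $\Gamma\sim_\QQ L+tK_F$ on $F$ such that
\begin{equation}\label{eq:valuative}
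v(\Gamma)\geq q^{-1}v(\fb_q|_F)-tA(v)\quad\text{for all divisorial }v .
\end{equation}
For $s'<s$, its volume is at most $V_t\,z_t(s',\tau)$.
\end{lemma}

\begin{proof}
Let $\pi\colon Y'\to X$ be a log resolution of $\fb_q$ that dominates $Y$. Write $\pi^*L_{k-s}=P+\sum Z_jE_j$, where $P$ is semiample and $q\sum Z_jE_j$ is the divisor of $\fb_q$. We include among the $E_j$ all exceptional divisors and the divisors of the $v_i$. Put $A_j:=A(E_j)$. Let $\Delta:=\sum\Delta_jE_j$, where $\Delta_j$ is the point of $[0,1]$ closest to $Z_j/t-A_j+1$. Comparing coefficients, we find
\[
P+t(K_{Y'/B}+\Delta)=\pi^*(L_{k-s}+tK_{X/B})-\sum_j(Z_j-tA_j)^+E_j+Z',
\]
where $Z'$ is effective, exceptional, and has no component with $Z_j>tA_j$.

Choose a general $\Delta'\sim_\QQ P/t$, so that $(Y',\Delta+\Delta')$ is log canonical. By the weak positivity theorem \cite{Cam04}, \cite[Theorem 1.1]{Fuj17}, the direct image on $B$ of $p(K_{Y'/B}+\Delta+\Delta')$ is a nef vector bundle for divisible $p$. Its twist by a divisor of degree $2g$ is thus globally generated.

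A divisor $\Gamma$ satisfying \eqref{eq:valuative} defines a section of such a bundle on the fibre. Hence it extends to $X$ after this twist, and the extension vanishes to order at least $Z_j-tA_j$ along each $E_j$. In particular, it satisfies $v_i\geq\tau-a_i-tA(v_i)$. The twist is negligible as $p\to\infty$, and it is absorbed by $(s-s')H$.
\end{proof}

The series in Lemma \ref{lem:extension} contains the sections of $P|_F+tK_F$. Using \eqref{eq:siu} and letting $q\to\infty$, we obtain that for almost all $(s,\tau)$
\begin{equation}\label{eq:crude}
z_t(s,\tau)\geq z(s,\tau)-Ct .
\end{equation}

For $s<k$ we can do better. Fix a rational $s\in[0,k)$. For large divisible $q$, the restriction map $H^0(X,qL_{k-s})\to H^0(F,qL)$ is onto. Equip the target with the quotient of the filtration defined by $\ba$, and round its jumping numbers down to integers. An adapted basis defines a Fubini--Study function
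\[
\varphi=\max_j(\lambda_j-v(D_j))\quad\text{on }F,\qquad-T\leq\varphi\leq0,
\]
where $T:=1+|\tau_0|+\max|a_i|$. As $q\to\infty$, the level volumes $y(\tau)$ of $\varphi$ converge to $z(s,\tau)$, except possibly at the top level \cite{BC11}.

Let $\tau<\sup\varphi$ be rational, and let $\Gamma$ have level $\tau$ for $\varphi_t$. We apply \eqref{eq:logdisc} to the valuations $v/e$, for all rational $e>0$. By linear programming duality,
\[
v(\Gamma)+tA(v)\geq\sup_{e>0}\min_j\big(v(D_j)+e(\tau-\lambda_j)\big)=\min\Big\{\sum p_jv(D_j):\ p\in\Pi\Big\}.
\]
Here $\Pi$ is the rational polytope of probability vectors with $\sum p_j\lambda_j\geq\tau$. For each vertex $p$ of $\Pi$, the divisor $\sum p_jD_j$ is the restriction of a divisor in the class $L_{k-s}$ with $v_i\geq\tau-a_i$ for all $i$. So $\Gamma$ satisfies \eqref{eq:valuative} in a sufficiently divisible degree, and Lemma \ref{lem:extension} gives $z_t(s',\tau)\geq y_t(\tau)$ for $s'<s$.

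We now apply Lemma \ref{lem:fibre}, let $q\to\infty$, and let $s$ decrease to $s'$. For every $s\in[0,k)$ with $z(s,\tau_0)>0$, this gives
\begin{equation}\label{eq:fine}
\int_{\tau_0}^0\big(z_t(s,\tau)-z(s,\tau)\big)d\tau\geq t\,\Theta\big(z(s,\cdot)\big)-Ct^2T .
\end{equation}

\paragraph{Step 3. Integration over the slices.}

\begin{proposition}\label{prop:outer}
Estimate (C) holds.
\end{proposition}

\begin{proof}
Let $t_1>0$, put $\theta:=\theta(t_1)$ as in Lemma \ref{lem:vertical}, and suppose that $z(0,\tau_0)>1-\theta$. Define
\[
s_*:=\sup\{s:z(s,\tau_0)>1-\theta\},\qquad s_1:=\min(k,s_*),\qquad s_2:=\sup\{s:z(s,\tau_0)>0\}.
\]
We have $s_*-s_1\leq C_0$. If $s_*<s_2$, then $z(s_*,\tau_0)=1-\theta$, and $\min(z,1-z)\geq\theta z$ on $(s_*,s_2)$. Concavity of $z^{1/m}$ then gives $S(\tau_0)\geq\theta(1-\theta)(s_2-s_*)/(m+1)$. In either case,
\begin{equation}\label{eq:window}
s_2-s_1\leq C\theta^{-1}\big(S(\tau_0)+1\big).
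\end{equation}

In \eqref{eq:slices}, we use \eqref{eq:fine} for $s<s_1$ and \eqref{eq:crude} for $s_1<s<s_2$. For $s>s_2$ and $\tau\geq\tau_0$, we simply have $z=0\leq z_t$. Together with \eqref{eq:Nlevel}, this yields
\[
\cN(\phi)-\cN(\phi^{\tau_0})\geq\int_0^{s_1}\Theta\big(z(s,\cdot)\big)\,ds-C(s_2-s_1+1)|\tau_0| .
\]
We estimate the three terms of $\Theta$ in turn. First,
\[
\int_0^{s_1}\!\!\int_{\tau_0}^0\min(z,1-z)\,d\tau\,ds\geq\int_{\tau_0}^0S\,d\tau-(s_2-s_1)|\tau_0| .
\]
Second, $\int_0^{s_1}(1-z(s,\tau_0))\,ds\leq S(\tau_0)$, because $\theta<1/2$. Third, let $\tilde z$ and $\tilde\phi$ be the quantizations with parameter $t_1$. By Lemma \ref{lem:vertical}, $\tilde z=1$ for $s<s_1$ and $\tau\leq\tau_0$. Since $\tilde z\geq z$ everywhere, \eqref{eq:quant} gives
\[
\int_0^{s_1}\!\!\int_{-\infty}^{\tau_0}(1-z)\,d\tau\,ds\leq\bar k\big(E(\tilde\phi)-E(\phi^{\tau_0})\big)\leq t_1\cA(\phi^{\tau_0}).
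\]
The constant $C$ in $\Theta$ does not depend on $t_1$. Choosing $t_1:=\varepsilon/C$ and using \eqref{eq:window}, we obtain (C).
\end{proof}

All the estimates used in the proof of Theorem \ref{thm:main} are now established.

\section{Examples of the local threshold}

\begin{proof}[Proof of Theorem \ref{thm:examples}(i)]
Let $F$ be a curve of genus at least $2$. Blow up a point of $F\times B$ lying over $b$, with exceptional curve $E_0$. Then blow up five general points of $E_0$, with exceptional curves $E_1,\dots,E_5$. Finally, blow up one general point on each of $E_1,\dots,E_5$, with exceptional curves $G_i$. On the resulting surface $X$ we have $E_0^2=-6$ and $E_i^2=-2$ for $i\geq1$.

Let $Z_1$ be the exceptional $\QQ$-divisor with $Z_1\cdot E_i=0$ for $0\leq i\leq5$ and $Z_1\cdot G_i=-1$. For small $\varepsilon>0$, the class $L_0:=K_F-\varepsilon Z_1$ is $f$-nef, and $E_0,\dots,E_5$ are the only vertical curves on which it vanishes.

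Consider the vertical set with the single valuation $\ord_{E_0}$ and weight $-x_0$. Put $x:=\tau+x_0\in(0,x_0)$ and $Z:=E_0+\frac12\sum_{i\geq1}E_i$. For small $x_0$ and large $k$, the positive part of $L_0+kH-xE_0$ is $L_0+kH-xZ$. We have $Z\cdot K_X=4$, $Z\cdot E_0=-7/2$ and $Z\cdot L_0=0$. Therefore
\[
\Psi_b(\tau)=-\frac xV\,Z\cdot(K_X+E_0)+O(x^2)=-\frac{x}{2V}+O(x^2).
\]
Thus $\int\Psi_b\,d\tau<0$ for small $x_0$. Positive products are continuous on the big cone, so this persists when $L_0$ is replaced by a nearby $f$-ample class $L$ with $L-L_0$ vertical. For such $L$ we get $\sloc<0$. Condition \eqref{eq:star} is clear, and $\lambda\to0$ as $L\to K_F$.

It remains to estimate $\gamma$. Let $Y$ be a model of $F\times B$ that is snc over the point in question, and let $P=K_F+kH-Z'$ be a nef class on $Y$ with $Z'$ vertical. Here $\bar S=-1$, so the corresponding CM degree is
\[
\frac1V\Big(P\cdot(K_{Y/B}+Y_{b,\mathrm{red}}-Y_b-K_F)-\tfrac12Z'^2\Big).
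\]
The first term is non-negative because $(F\times B,F\times\{b\})$ is log canonical. The second is non-negative by Zariski's lemma. Hence $1-\gamma_b\leq\lambda$. By Lemma \ref{lem:local}, the same computation gives $\gamma_{b'}=1$ for $b'\neq b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(ii)]
A smooth fibre is canonically polarized, so it is K\"ahler--Einstein and has finitely many automorphisms. For $L$ near $K_X$, condition \eqref{eq:star} follows from \cite{LS94}.

Choose $k_1$ such that $K_X+k_1H$ is ample. After adding $k_1H$ to $L$, we can write $K_X+k_1H=L+\zeta$, where $\varepsilon L\pm\zeta$ are nef and $\varepsilon$ is small. The constants of Lemmas \ref{lem:izumi}, \ref{lem:barrier} and \ref{lem:continuity} stay bounded when $L$ varies in a compact set of ample classes. To see this, use a fixed very ample class to cut out curves in the proof of Lemma \ref{lem:izumi}.

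Let $\phi$ come from a free set. By (F3) we have $\cE_H(\phi)=0$, so $\cN=\cA+\cE_L+\cE_\zeta$. The level classes of the barrier $u$ are $L_k-f^*G_\tau$, so $\cE_\zeta(u)=0$. Lemma \ref{lem:continuity} with $\psi=u$, together with \eqref{eq:gap}, gives $|\cE_\zeta(\phi)|\leq C\varepsilon\cA(\phi)$. Finally,
\[
\cE_L(\phi)=\frac1V\int_{-\infty}^0\Big(\langle\Lambda_\tau^m\rangle\cdot L_k-\frac mn\vol(\Lambda_\tau)-\frac1nL_k^n\Big)d\tau .
\]
The Khovanskii--Teissier inequality gives $\langle\Lambda_\tau^m\rangle\cdot L_k\geq\vol(\Lambda_\tau)^{m/n}(L_k^n)^{1/n}$. Since $L_k^n-\vol(\Lambda_\tau)$ stays bounded as $k\to\infty$, the integrand is at least $-O(1/k)$. By Lemma \ref{lem:local} it does not depend on $k$, so it is non-negative. We conclude that $\sloc\geq1-C\varepsilon>0$.
\end{proof}

{\small
\begin{thebibliography}{DS21b}
\setlength{\itemsep}{0pt}
\bibitem[AZ22]{AZ22} H.~Abban and Z.~Zhuang. K-stability of Fano varieties via admissible flags. \emph{Forum Math. Pi} 10, 2022.
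\bibitem[BBJ21]{BBJ21} R.~Berman, S.~Boucksom and M.~Jonsson. A variational approach to the Yau--Tian--Donaldson conjecture. \emph{J. Amer. Math. Soc.} 34, 2021.
\bibitem[BDL20]{BDL20} R.~Berman, T.~Darvas and C.~H.~Lu. Regularity of weak minimizers of the K-energy and applications to properness and K-stability. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.
\bibitem[BC11]{BC11} S.~Boucksom and H.~Chen. Okounkov bodies of filtered linear series. \emph{Compos. Math.} 147, 2011.
\bibitem[BFJ09]{BFJ09} S.~Boucksom, C.~Favre and M.~Jonsson. Differentiability of volumes of divisors and a problem of Teissier. \emph{J. Algebraic Geom.} 18, 2009.
\bibitem[BJ22]{BJ22} S.~Boucksom and M.~Jonsson. Global pluripotential theory over a trivially valued field. \emph{Ann. Fac. Sci. Toulouse Math.} 31, 2022.
\bibitem[BJ18]{BJI} S.~Boucksom and M.~Jonsson. A non-Archimedean approach to K-stability. arXiv:1805.11160.
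\bibitem[BJ23]{BJII} S.~Boucksom and M.~Jonsson. A non-Archimedean approach to K-stability, II: divisorial stability and openness. \emph{J. Reine Angew. Math.} 805, 2023.
\bibitem[BJ25]{BJ25} S.~Boucksom and M.~Jonsson. On the Yau--Tian--Donaldson conjecture for weighted cscK metrics. arXiv:2509.15016.
\bibitem[Cam04]{Cam04} F.~Campana. Orbifolds, special varieties and classification theory. \emph{Ann. Inst. Fourier} 54, 2004.
\bibitem[CP21]{CP21} G.~Codogni and Z.~Patakfalvi. Positivity of the CM line bundle for families of K-stable klt Fano varieties. \emph{Invent. Math.} 223, 2021.
\bibitem[DZ25]{DZ25} T.~Darvas and K.~Zhang. A YTD correspondence for constant scalar curvature metrics. arXiv:2509.15173.
\bibitem[DZ26]{DZ26} T.~Darvas and K.~Zhang. Understanding entropy using Aubin--Yau deformations. arXiv:2610.21198.
\bibitem[DR19]{DR19} R.~Dervan and J.~Ross. Stable maps in higher dimensions. \emph{Math. Ann.} 374, 2019.
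\bibitem[DS21a]{DS21a} R.~Dervan and L.~M.~Sektnan. Optimal symplectic connections on holomorphic submersions. \emph{Comm. Pure Appl. Math.} 74, 2021.
\bibitem[DS21b]{DS21b} R.~Dervan and L.~M.~Sektnan. Moduli theory, stability of fibrations and optimal symplectic connections. \emph{Geom. Topol.} 25, 2021.
\bibitem[Don01]{Don01} S.~K.~Donaldson. Scalar curvature and projective embeddings, I. \emph{J. Differential Geom.} 59, 2001.
\bibitem[Fin04]{Fin04} J.~Fine. Constant scalar curvature K\"ahler metrics on fibred complex surfaces. \emph{J. Differential Geom.} 68, 2004.
\bibitem[Fin07]{Fin07} J.~Fine. Fibrations with constant scalar curvature K\"ahler metrics and the CM-line bundle. \emph{Math. Res. Lett.} 14, 2007.
\bibitem[FR06]{FR06} J.~Fine and J.~Ross. A note on positivity of the CM line bundle. \emph{Int. Math. Res. Not.}, 2006.
\bibitem[Fuj17]{Fuj17} O.~Fujino. Notes on the weak positivity theorems. \emph{Adv. Stud. Pure Math.} 74, 2017.
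\bibitem[Hat22a]{Hat22a} M.~Hattori. On fibration stability after Dervan--Sektnan and singularities. arXiv:2202.09992.
\bibitem[Hat22b]{Hat22b} M.~Hattori. On K-stability of Calabi--Yau fibrations. arXiv:2203.11460.
\bibitem[JSS19]{JSS19} W.~Jian, Y.~Shi and J.~Song. A remark on constant scalar curvature K\"ahler metrics on minimal models. \emph{Proc. Amer. Math. Soc.} 147, 2019.
\bibitem[Laz04]{Laz04} R.~Lazarsfeld. \emph{Positivity in algebraic geometry I, II}. Springer, 2004.
\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c{t}\u{a}. Convex bodies associated to linear series. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42, 2009.
\bibitem[LS94]{LS94} C.~LeBrun and S.~Simanca. Extremal K\"ahler metrics and complex deformation theory. \emph{Geom. Funct. Anal.} 4, 1994.
\bibitem[Li22]{Li22} C.~Li. Geodesic rays and stability in the cscK problem. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55, 2022.
\bibitem[Oda13]{Oda13} Y.~Odaka. The GIT stability of polarized varieties via discrepancy. \emph{Ann. of Math.} 177, 2013.
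\bibitem[Ort23]{Ort23} A.~Ortu. Optimal symplectic connections and deformations of holomorphic submersions. \emph{Adv. Math.} 414, 2023.
\bibitem[PTT23]{PTT} C.-M.~Pan, T.~D.~T\^o and A.~Trusiani. Singular cscK metrics on smoothable varieties. arXiv:2312.13653.
\bibitem[P\u{a}u17]{Pau17} M.~P\u{a}un. Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature. \emph{Adv. Stud. Pure Math.} 74, 2017.
\bibitem[Tro91]{Tro91} M.~Troyanov. Prescribing curvature on compact surfaces with conical singularities. \emph{Trans. Amer. Math. Soc.} 324, 1991.
\bibitem[Tru26]{Tru26} A.~Trusiani. A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations. arXiv:2605.30063.
\bibitem[Xia23]{Xia23} M.~Xia. Pluripotential-theoretic stability thresholds. \emph{Int. Math. Res. Not.}, 2023.
\bibitem[XZ20]{XZ20} C.~Xu and Z.~Zhuang. On positivity of the CM line bundle on K-moduli spaces. \emph{Ann. of Math.} 192, 2020.
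\end{thebibliography}}

\end{document}
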